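\documentclass[12pt]{amsart}

\usepackage[top=1.6cm,bottom=2cm,left=1.1in,right=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Mb}{\overline M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\sm}{\mathsf m}
\newcommand{\se}{\mathsf e}
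\newcommand{\sn}{\mathsf n}
\newcommand{\sq}{\mathsf q}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[The Dirichlet problem for Hessian type equations]
{The Dirichlet Problem for Hessian Type Equations:
Compact Subvarieties and a Numerical Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a numerical criterion for the Dirichlet problem for the $J$-equation, and for all complex Hessian and Hessian quotient equations, on compact K\"ahler manifolds with boundary. This answers a question of Sz\'ekelyhidi. First, if the Levi form of the boundary lies in the G{\aa}rding cone $\Gamma_{k-1}$, we show that the compact subvarieties of dimension greater than $n-k$ fill a compact analytic set, and that a strictly $k$-subharmonic defining function exists exactly when this set is empty. For $k=n$ this is a theorem of Grauert. Second, we show that intersection numbers on these subvarieties decide solvability. Finally, among general concave equations, we determine exactly those for which compact subvarieties are the only obstruction.
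\end{abstract}

\maketitle

\section{Introduction}

Let $(\Mb,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq2$, with interior $M$ and nonempty smooth boundary. Let $\chi$ be a smooth closed real $(1,1)$-form, and put $\chi_u:=\chi+\ddb u$. Denote by $\sigma_j$ the elementary symmetric functions, with $\sigma_0=1$ and $\sigma_j=0$ for $j<0$, and by $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$ the G{\aa}rding cones, with $\Gamma_0$ the whole space. Symmetric functions and sets are applied to $(1,1)$-forms through their eigenvalues with respect to $\omega$. For $0\leq l<k\leq n$, $c>0$ and $\varphi\in C^\infty(\partial M)$, we consider the Dirichlet problem
\begin{equation}\label{eq:quotient}
\sigma_k(\chi_u)=c\,\sigma_l(\chi_u),\qquad \chi_u\in\Gamma_k,\qquad u|_{\partial M}=\varphi .
\end{equation}
It contains the $J$-equation ($k=n$, $l=n-1$) and the $k$-Hessian equation ($l=0$).

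On a closed manifold, solvability is decided by intersection numbers. After the theorem of Demailly--P\u aun~\cite{DP} on the K\"ahler cone, this was proved for the $J$-equation by Chen~\cite{Chen}, Datar--Pingali~\cite{DaP} and Song~\cite{Song}. For Hessian and Hessian quotient equations, Chen--Nie--Xu~\cite{CNX} obtained a uniform criterion on projective manifolds, and Fu--Li--Zhang--Zhang~\cite{FLZZ1} proved the criterion on K\"ahler manifolds. In the semistable case, Fu--Zhang~\cite{FZ} showed that the destabilizing prime divisors of the $J$-equation form a finite exceptional family. Subvarieties of all dimensions were then treated by Liu~\cite{Liu}, Fang--Ma~\cite{FM} and Fu--Li--Zhang--Zhang~\cite{FLZZ2}.

On a manifold with boundary, the general existence theory assumes a subsolution. It applies to the equations of Caffarelli--Nirenberg--Spruck type
\begin{equation}\label{eq:general}
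f(\chi_u)=\psi,\qquad \chi_u\in\Gamma,\qquad u|_{\partial M}=\varphi .
\end{equation}
Here $\Gamma\subsetneq\R^n$ is an open convex symmetric cone containing $\Gamma_n$. The function $f$ is smooth, symmetric and concave on $\Gamma$, with $\partial f/\partial\lambda_i>0$ and $\lim_{t\to\infty}f(t\lambda)=\sup_\Gamma f$ for $\lambda\in\Gamma$. The function $\psi$ is smooth, and $\sup_{\partial\Gamma}f<\psi<\sup_\Gamma f$. Problem~\eqref{eq:quotient} corresponds to $f=(\sigma_k/\sigma_l)^{1/(k-l)}$.

\begin{theorem}[Collins--Picard~\cite{CP} for $\sigma_k$, Feng--Ge--Zheng~\cite{FGZ}, Yuan~\cite{Yuan}]\label{thm:known}
Let $\chi$ be a smooth real $(1,1)$-form, not necessarily closed. If some $\underline u\in C^\infty(\Mb)$ satisfies $\chi_{\underline u}\in\Gamma$, $f(\chi_{\underline u})\geq\psi$ and $\underline u|_{\partial M}=\varphi$, then~\eqref{eq:general} has a unique smooth solution.
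\end{theorem}

Let $\Gamma_\infty\subset\R^{n-1}$ be the projection of $\Gamma$. On a domain in $\mathbb C^n$, subsolutions exist for all data when the Levi form of the boundary lies in $\Gamma_\infty$; see~\cite{CNS,Li}. The construction uses the function $|z|^2$, which has no substitute on a manifold. In the introduction of~\cite{Sz}, Sz\'ekelyhidi proposed that on a K\"ahler manifold, convexity of the boundary together with a geometric condition on the compact subvarieties of the interior should produce a subsolution. This paper settles that question.

For $\Gamma=\Gamma_k$ we have $\Gamma_\infty=\Gamma_{k-1}$. We call $\partial M$ \emph{strictly $(k-1)$-pseudoconvex} if its Levi form lies in $\Gamma_{k-1}\subset\R^{n-1}$. A smooth function $v$ is \emph{strictly $k$-subharmonic} if $\ddb v\in\Gamma_k$. Set
\[
p:=n-k+1,\qquad
N_k:=\bigcup\{V\subset M \mid V\text{ compact, irreducible, analytic},\ \dim V\geq p\}.
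\]
By the maximum principle, no strictly $k$-subharmonic function exists on $M$ unless $N_k=\varnothing$. Our first result is the converse, together with a finiteness statement.

\begin{theorem}\label{thm:levi}
Suppose that $\partial M$ is strictly $(k-1)$-pseudoconvex. Then $N_k$ is a compact analytic subset of $M$. For every neighborhood $U$ of $N_k$, there is a smooth function on $\Mb$ which is strictly $k$-subharmonic outside $U$. Moreover, $\Mb$ has a strictly $k$-subharmonic defining function if and only if $N_k=\varnothing$.
\end{theorem}

For $k=n$, this is the K\"ahler case of Grauert's solution of the Levi problem~\cite{Gr}. For general $k$, it shows that if $N_k=\varnothing$, then $M$ is $p$-complete, so that $H^q(M,\mathcal F)=0$ for all coherent $\mathcal F$ and $q\geq p$ by~\cite{AG}. The K\"ahler assumption cannot be dropped; see Remark~\ref{rem:hermitian}. One may also view Theorem~\ref{thm:levi} as a finiteness theorem in the spirit of~\cite{FZ}: the form $\chi=0$ lies on the boundary of the cone, and every compact subvariety of dimension at least $p$ is destabilizing.

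The obstructions to subsolutions are certain $\partial\bar\partial$-closed currents, which we call $\Gamma$-cycles (Definition~\ref{def:cycle}). We deduce Theorem~\ref{thm:levi} from the following statement about them.

\begin{proposition}\label{prop:key}
Suppose that $\partial M$ is strictly $(k-1)$-pseudoconvex. Then $N_k$ is a compact analytic set, and every $\Gamma_k$-cycle is supported in $N_k$.
\end{proposition}

Our second result is the numerical criterion. For a closed form $\theta$ and a compact irreducible subvariety $V\subset M$ of dimension $m\geq p$ and codimension $q=n-m$, define
\[
I_V(\theta):=\binom{m}{k-q}\int_V\theta^{k-q}\wedge\omega^{n-k}
-c\binom{m}{l-q}\int_V\theta^{l-q}\wedge\omega^{n-l},
\]
where the second term is omitted if $q>l$.

\begin{theorem}\label{thm:numerical}
Suppose that $\partial M$ is strictly $(k-1)$-pseudoconvex. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
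\item Problem~\eqref{eq:quotient} has a smooth solution for every $\varphi$.
\item Problem~\eqref{eq:quotient} has a smooth solution for some $\varphi$.
\item $I_V(\chi+t\omega)>0$ for all $t\geq0$ and all compact irreducible $V\subset M$ with $\dim V\geq p$.
\end{enumerate}
If $\chi\in\Gamma_k$, it suffices to take $t=0$ in \textup{(iii)}. If $l=0$, then $c$ may be any smooth positive function.
\end{theorem}

In particular,~\eqref{eq:quotient} is always solvable when $N_k=\varnothing$. Our last result describes how far this principle extends.

\begin{theorem}\label{thm:cones}
Let $f$ and $\Gamma$ be as in~\eqref{eq:general}. Call $u$ a strict subsolution where $\chi_u\in\Gamma$ and $f(\chi_u)>\psi$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Suppose that $\Gamma_{k-1}\subset\Gamma_\infty$ and that $\partial M$ is strictly $(k-1)$-pseudoconvex. Then~\eqref{eq:general} has a smooth solution if and only if there is a strict subsolution near $N_k$. Here $\chi$ need not be closed.
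\item Suppose that $\Gamma_\infty$ is none of $\Gamma_0,\dots,\Gamma_{n-1}$, and let $\psi$ be constant. Then there are a K\"ahler manifold $(\Mb,\omega)$ with Levi form in $\Gamma_\infty$ and a closed form $\chi$ such that strict subsolutions exist near every compact analytic subset of $M$, but no $u$ satisfies $\chi_u\in\Gamma$ on $\Mb$.
\end{enumerate}
\end{theorem}

Thus, under the natural condition that the Levi form lie in $\Gamma_\infty$, compact subvarieties are the only obstruction precisely when $\Gamma_\infty$ is a G{\aa}rding cone. This holds for the Monge--Amp\`ere equation for $(n-1)$-plurisubharmonic functions~\cite{FWW}. It fails for the analogous equation for $s$-plurisubharmonic functions when $2\leq s\leq n-2$.

The main work is Proposition~\ref{prop:key}, which as far as we know is new for $1<k<n$. The closed case~\cite{FLZZ1,FLZZ2} rests on subsolutions with quasi-plurisubharmonic potentials. Since our boundary is not pseudoconvex, we work directly with $k$-subharmonic functions. We construct such functions with bounded energy and truncated logarithmic poles along all cycles, and intersect their Hessians repeatedly, as in Demailly's proof of the self-intersection inequality~\cite{Dem92}. The products are not positive currents. However, their Lelong ratios are almost monotone after averaging over suitable measures, and this is enough to reach Siu's theorem~\cite{Siu}. Logarithmic poles of $k$-subharmonic functions along a given submanifold were studied by Chu--McCleerey~\cite{CM}. The passage from intersection numbers to a subsolution near $N_k$ adapts the induction used in the closed case.

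Section 2 collects pointwise inequalities, regularization lemmas and the duality with cycles. Proposition~\ref{prop:key} and Theorem~\ref{thm:levi} are proved in Section 3. Section 4 solves the Dirichlet problem, and Section 5 constructs the counterexamples.

\section{Preliminaries}

\subsection{The G{\aa}rding cones}

Let $\cC\subset\R^n$ be nonempty, open, convex and symmetric, with $\cC+\Gamma_n\subset\cC$, and let $\cC_\infty\subset\R^{n-1}$ be its projection. For a $(1,0)$-form $\xi\neq0$, eigenvalue interlacing and \cite[Lemma 1.2]{CNS} give
\begin{equation}\label{eq:restriction}
\gamma|_{\ker\xi}\in\cC_\infty
\iff \gamma+s\ii\,\xi\wedge\bar\xi\in\cC\ \text{ for large }s .
\end{equation}
For integers $l<k$, put $P_{k,l}=\sigma_k-c\sigma_l$ and $\cC_{k,l}=\Gamma_k\cap\{P_{k,l}>0\}$. For $k\leq0$, let $\cC_{k,l}$ be the whole space. The concavity and monotonicity of $(\sigma_k/\sigma_l)^{1/(k-l)}$ show that $\cC_{k,l}$ is such a set and that $(\cC_{k,l})_\infty=\cC_{k-1,l-1}$. Note that $\cC_{k,l}=\Gamma_k$ for $l<0$. We also use G{\aa}rding's inequality~\cite{Ga}:
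\begin{equation}\label{eq:garding}
\gamma_1\wedge\dots\wedge\gamma_k\wedge\omega^{n-k}\geq0
\qquad\text{for }\gamma_i\in\overline\Gamma_k .
\end{equation}

\begin{lemma}\label{lem:algebra}
Let $\gamma\in\Gamma_k$ have eigenvalues $\lambda_1\geq\dots\geq\lambda_n$ and positive part $\gamma_+$. For $1\leq j\leq k-1$, put $e_j=\lambda_1\cdots\lambda_{j-1}\lambda_k$. With $C=C(n)$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\gamma^j|\leq C\sigma_j$, \ $|\gamma^j-\gamma_+^j|\leq Ce_j$, \ and \ $e_j^{k-j}\leq\sigma_{j-1}^{k-j-1}\sigma_{k-1}$.
\item For every $(1,0)$-form $\xi$,
\[
|\xi\wedge\gamma^j|^2\,\omega^n\leq C\sigma_j\,\ii\,\xi\wedge\bar\xi\wedge\gamma^j\wedge\omega^{n-j-1}.
\]
\item For a $p$-plane $L$, let $Q_j(\gamma,L)$ be the maximum of $\sigma_j(\gamma|_H)$ over the $(p+j-1)$-planes $H\supset L$. Then $e_j^2\leq C\sigma_jQ_j(\gamma,L)$.
\end{enumerate}
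\end{lemma}

\begin{proof}
(a) By~\eqref{eq:restriction}, $\lambda_k+\dots+\lambda_n>0$, so $|\lambda_i|\leq n\lambda_k$ for $i\geq k$. Also $\sigma_j(\lambda)\geq\lambda_1\sigma_{j-1}(\lambda|1)$, and by iteration $\sigma_j\geq\lambda_1\cdots\lambda_j$. The three inequalities follow.

(b) For every real vector $x$, writing $x_I=\prod_{i\in I}x_i$, we have
\[
\sigma_j(x)^2-\sigma_{j-1}(x)\sigma_{j+1}(x)
=\sum_{s=0}^j\Big(\int_0^1t^{j-s}(1-t)^s\,dt\Big)\sum_{|I|=s}x_I^2\,\sigma_{j-s}(x|I)^2 .
\]
Indeed, a monomial with $j-r$ squared and $2r$ simple variables has coefficient $\binom{2r}{r}/(r+1)$ on both sides. Take $x=(\lambda|i)$ and keep only the term $s=j$. Since $\sigma_{j+1}(\lambda)>0$ gives $-\sigma_{j+1}(x)\leq\lambda_i\sigma_j(x)$, we obtain
\[
\sum_{|I|=j,\ i\notin I}\lambda_I^2\leq(j+1)\,\sigma_j(\lambda|i)\,\sigma_j(\lambda).
\]
Multiply by $|\xi_i|^2$ and sum over $i$.

(c) Choose $H$ containing $L$ and the first $j-1$ eigenvectors, and let $H'\supset H$ have dimension $p+j$. Then $\gamma|_{H'}\in\Gamma_{j+1}$. Part (b) on $H'$, with $\ker\xi=H$, gives $|(\gamma|_H)^j|^2\leq C\sigma_j(\gamma)\sigma_j(\gamma|_H)$. By interlacing, the $j$-th eigenvalue of $\gamma|_H$ is at least $\lambda_k$. Hence $e_j\leq C|(\gamma|_H)^j|$.
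\end{proof}

\subsection{Viscosity subsolutions}

This subsection applies on any K\"ahler manifold. For $\cC\neq\R^n$ as above, set
\[
F(\gamma)=F_{\cC}(\gamma):=\sup\{s\mid\gamma-s\omega\in\cC\}.
\]
This function is concave, nondecreasing, Lipschitz and unitarily invariant, and $F(\gamma+s\omega)=F(\gamma)+s$. Let $\theta$ be a smooth real $(1,1)$-form. For nonsmooth $u$, inequalities for $F(\theta_u)$ are meant in the viscosity sense. We call $u$ \emph{$k$-subharmonic} if $F_{\Gamma_k}(\ddb u)\geq0$. On a compact manifold, with or without boundary, the comparison principle and Perron's method apply to $F(\theta_u)=b_0+b_1u$ when $b_0,b_1$ are continuous and $b_1>0$; see~\cite{CIL,AFS}.

In the next lemma, $x$ ranges over a relatively compact open set, and $d$ is the Riemannian distance.

\begin{lemma}\label{lem:reg}
Let $u$ be upper semicontinuous with $F(\theta_u)\geq g$, where $g$ is continuous.
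\begin{enumerate}[label=\textup{(\alph*)}]
\item If $u$ is continuous and $\varepsilon>0$, there is a smooth $u'$ with $|u'-u|<\varepsilon$ and $F(\theta_{u'})>g-\varepsilon$.
\item Suppose $u\leq0$. For $\delta,\varepsilon>0$ and small $r_0>0$, the function
\[
\hat u(x):=\max\Big\{0,\ \sup_{d(x,y)\leq r_0}\Big(u(y)-\frac\delta2\log\frac{d(x,y)^2+\varepsilon^2}{r_0^2}\Big)\Big\}
\]
is continuous. If $\hat u(x)>0$, a maximizing point $y$ satisfies $d(x,y)<r_0$ and $u(y)>-\delta\log(r_0/\varepsilon)$, and
\[
F(\theta_{\hat u})(x)\geq g(y)-C_0\delta-C_0r_0\|\nabla\theta\|_\infty .
\]
The constant $C_0>0$ depends only on $n$ and a curvature bound.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $\sup_y\{u(y)-\kappa(d(x,y))\}$ with $\kappa$ smooth and nondecreasing. Suppose that a smooth $\phi$ touches this function from above at $x_0$, and that the supremum is attained at a nearby point $y_0$ at distance $d_0$. Let $\Pi$ be parallel transport from $y_0$ to $x_0$, which is unitary. The Jacobi equation gives
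\[
d(\exp_{x_0}\Pi X,\exp_{y_0}X)\leq d_0(1+C|X|^2).
\]
Hence $\phi(\exp_{x_0}\Pi X)+\kappa(d_0(1+C|X|^2))$ touches $u(\exp_{y_0}X)$ from above at $X=0$. Therefore
\begin{equation}\label{eq:supconv}
F(\theta_\phi)(x_0)\geq g(y_0)-Cd_0\kappa'(d_0)-Cd_0\|\nabla\theta\|_\infty .
\end{equation}
In (b) we have $d_0\kappa'(d_0)\leq\delta$, and $\hat u$ is a supremum of uniformly Lipschitz functions. This proves (b).

For (a), by~\eqref{eq:supconv} with $\kappa(d)=sd^2$ and $s\to\infty$, we may assume that $u$ is semiconvex. The singular part of $\theta_u$ is then nonnegative. Its absolutely continuous part $\gamma$ satisfies $\gamma\geq-C\omega$ and $F(\gamma)\geq g$ almost everywhere. If the metric changes by a factor $1\pm\tau$, the new eigenvalues of $\gamma$ are at least $(1-2\tau)\lambda_i-C'\tau$, so $F\geq g-C''\tau$ by concavity. By Jensen's inequality, mollification in charts thus gives smooth functions with $F>g-o(1)$. They are patched by Richberg's regularized maximum construction \cite[Chapter I, \S5]{Dem}, which preserves such inequalities because $F$ is concave and nondecreasing.
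\end{proof}

By Lemma~\ref{lem:reg}(a), the Bedford--Taylor calculus applies to continuous $k$-subharmonic functions; see~\cite{Bl05,DK}. The products~\eqref{eq:garding} of their Hessians are positive measures. By Lemma~\ref{lem:algebra}(a), the currents $(\ddb u)^j$ with $j\leq k-1$ have order zero and are dominated by their traces. All these products are continuous under uniform convergence.

\begin{lemma}\label{lem:measure}
Let $\cC=\cC_{k,l}$ with $k\geq1$, $P=P_{k,l}$ and $P'=\sum_i\partial P/\partial\lambda_i$. Suppose that $\theta$ is closed and that $F(\theta_u)=g\geq0$, with $u$ and $g$ continuous. Then, as measures, $P'(\theta_u)\omega^n\geq0$ and $P(\theta_u)\omega^n\leq gP'(\theta_u)\omega^n$.
\end{lemma}

\begin{proof}
The polynomial $P$ vanishes on $\partial\cC$. By~\eqref{eq:restriction}, its first and second partial derivatives are nonnegative on $\cC$. Hence $P\leq FP'$ on $\overline\cC$.

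On a coordinate ball, approximate $g$ uniformly by smooth $g_i>0$, and approximate the boundary values of $u$ uniformly by smooth data. With these data, Theorem~\ref{thm:known} solves $P(\theta_{u_i}-g_i\omega)=0$ if $l\geq0$, and $\sigma_k(\theta_{u_i}-g_i\omega)=1/i$ if $l<0$. Subsolutions are obtained from large multiples of $|z|^2$. Then $0<F(\theta_{u_i})\to g$ uniformly. Comparing $u$ with $u_i\pm\varepsilon|z|^2$ shows that $u_i\to u$ uniformly, and the inequalities pass to the limit.
\end{proof}

\subsection{Cycles}

The following duality is in the spirit of Sullivan~\cite{Su} and Harvey--Lawson~\cite{HL}.

\begin{definition}\label{def:cycle}
A \emph{$\Gamma$-cycle} is a current $S(\gamma)=\int\langle\gamma,A\rangle\,d\mu$ of bidimension $(1,1)$ such that $S(\ddb\phi)=0$ for all $\phi\in C^\infty(\Mb)$. Here $\mu$ is a finite positive measure on $\Mb$, and $A$ is a Borel field of real $(1,1)$-vectors with $\langle\omega,A\rangle=1$ and $\langle\gamma,A\rangle\geq0$ for all $\gamma\in\Gamma$. We write $S=(\mu,A)$.
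\end{definition}

For $\Gamma=\Gamma_k$, it follows from~\eqref{eq:restriction} that $\rank A\geq p$. If $\rank A=p$, then $A$ is $1/p$ times the orthogonal projection onto its range, because the restrictions of $\Gamma_k$ to a $p$-plane fill the half-space $\Gamma_1$.

\begin{lemma}\label{lem:duality}
Let $\cC$ be an open subset of the bundle of real $(1,1)$-forms, with nonempty convex fibers and $\cC+\Gamma\subset\cC$. Let $L,Z\subset\Mb$ be compact, and suppose that every $\Gamma$-cycle supported in $L$ is supported in $Z$. If $\chi_{u_0}\in\cC$ on $Z$ for some smooth $u_0$, then $\chi_u\in\cC$ on $L$ for some $u\in C^\infty(\Mb)$.
\end{lemma}

\begin{proof}
Otherwise, the Hahn--Banach theorem gives a functional $S$ on the continuous forms over $L$ with $S(\ddb\phi)=0$ for all $\phi$, and $S(\gamma)>S(\chi)$ for all sections $\gamma$ of $\cC$. Since $\cC+\Gamma\subset\cC$, it is a $\Gamma$-cycle, so it is supported in $Z$. A section $\gamma$ equal to $\chi_{u_0}$ near $Z$ has $S(\gamma)=S(\chi)$, a contradiction.
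\end{proof}

\begin{lemma}\label{lem:cycles}
Let $S=(\mu,A)$ be a $\Gamma$-cycle with compact support in $M$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\rank A\geq m$ on a Borel set of positive measure, then this set contains a compact set $L$ with $\mu(L)>0$ and $\mu(L\cap B(y,r))\leq Cr^{2m-1}$ for all $y,r$. In particular, it has Hausdorff dimension at least $2m-1$.
\item If $Z\subset M$ is a compact analytic set, then $\mathbf 1_{M\setminus Z}S$ is a $\Gamma$-cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x$ be a $\mu$-Lebesgue point of $A$ with $m'=\rank A(x)\geq m$. After a linear change of coordinates $z=(z',z'')$ centered at $x$, the operator $\langle\ddb\,\cdot\,,A(x)\rangle$ is the Laplacian $\Delta'$ in $z'\in\mathbb C^{m'}$. Let $\zeta\geq0$ be a radial bump function equal to $1$ on the unit ball. For $0<\rho<1$, Newton's theorem gives a compactly supported $\phi_\rho(z')$ with
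\[
\Delta'\phi_\rho=\rho^{-2m'}\zeta(z'/\rho)-\zeta(z').
\]
Testing $S$ with $\phi_\rho(z'/r)\zeta(z''/r)$, we find
\[
\mu(B(x,\rho r/C))\leq C\rho^{2m}\mu(B(x,Cr))+C_\rho\int_{B(x,Cr)}|A-A(x)|\,d\mu ,
\]
where $C$ is independent of $\rho$ and $r$. Fix $\rho$ small and put $\tau=\rho/C^2$. Then $\mu(B(x,\tau r))\leq\tau^{2m-1}\mu(B(x,r))$ for all small $r$. By iteration, $\sup_rr^{1-2m}\mu(B(x,r))<\infty$. Choose $L$ on which this supremum is bounded.

(b) Let $\rho\leq0$ be quasi-plurisubharmonic, smooth outside $Z$, and tend to $-\infty$ along $Z$; see \cite[Lemma 2.1]{DP}. Put $h_i=\kappa(\rho/i)$, where $\kappa$ is smooth, convex and nondecreasing, $\kappa=0$ on $(-\infty,-1]$, and $\kappa(0)=1$. Then $\ddb h_i\geq-C\omega/i$. Since $S(\ddb h_i)=0$, we get $\int|\langle\ddb h_i,A\rangle|\,d\mu\to0$. Testing with $h_i^2$ gives $S(\ii\,\partial h_i\wedge\bar\partial h_i)\to0$. Now test with $h_i\phi$ and use the Cauchy--Schwarz inequality.
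\end{proof}

\section{The compact subvarieties of a $(k-1)$-pseudoconvex manifold}

This section proves Proposition~\ref{prop:key} and Theorem~\ref{thm:levi}. We assume that $\partial M$ is strictly $(k-1)$-pseudoconvex, and we write $F=F_{\Gamma_k}$.

If $\rho$ is a defining function, then $e^{s\rho}$ is strictly $k$-subharmonic near $\partial M$ for large $s$, by~\eqref{eq:restriction}. Composing with a convex function, we obtain a smooth $k$-subharmonic function $v_0$ with
\[
-1\leq v_0\leq0,\qquad v_0^{-1}(0)=\partial M,\qquad \ddb v_0\in\Gamma_k\ \text{ on }\{v_0>-1\}.
\]
Put $M_0=\{v_0=-1\}$, $M_1=\{v_0<-1/4\}$ and $U_0=\{v_0>-1/2\}$. Fix a cutoff function $\eta\in C_c^\infty(M)$ equal to $1$ on $M_1$. Let $K$ be the closure of the union of the supports of all $\Gamma_k$-cycles. Testing with $v_0$ shows that $K\subset M_0$. For a compact irreducible $V$ of dimension $m\geq p$, the current $[V]\wedge\omega^{m-1}$ is a $\Gamma_k$-cycle. Hence $N_k\subset K$.

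We argue by induction on $k$. For $k=1$, testing with a solution of $\Delta v=1$ shows that $K=\varnothing$. From now on $k\geq2$, and Proposition~\ref{prop:key} is assumed for $k-1$. Thus $N':=N_{k-1}$ is a compact analytic set which supports every $\Gamma_{k-1}$-cycle.

\subsection{The energy class}

Let $\cE$ be the convex cone of functions $w\in C^0(\Mb)$ which are $k$-subharmonic in $M$ and satisfy $sv_0\leq w\leq0$ for some $s>0$. Put
\[
H_j(w)=(\ddb w)^j\wedge\omega^{n-j},\qquad E(w)=\int_MH_k(w).
\]
The next lemma adapts arguments of B{\l}ocki~\cite{Bl93} and Cegrell~\cite{Ce}. Its point is that no strictly $k$-subharmonic function is needed on $M_0$.

\begin{lemma}\label{lem:energy}
For $w,w'\in\cE$, the energy $E(w)$ is finite, and
\begin{gather}
E(w+w')\leq C\big(E(w)+E(w')\big),\label{eq:sum}\\
\int_{U_0}(-w')H_j(w)\leq C\big(1+E(w)+E(w')\big),\qquad 0\leq j\leq k-1,\label{eq:collar}\\
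\int_MH_j(w)\leq CE(w)^{j/k},\qquad 1\leq j\leq k.\label{eq:poincare}
\end{gather}
\end{lemma}

\begin{proof}
Let $v$ be continuous and $k$-subharmonic, with $-1\leq v\leq0$. Let $\Omega$ be the product of $\omega^{n-k}$ and $k-1$ Hessians of continuous $k$-subharmonic functions. For $s\geq1$, the function $\phi=(-w-\varepsilon)_+^s$ has compact support, and $\ddb\phi\wedge\Omega\geq-s(-w)^{s-1}\ddb w\wedge\Omega$. Integrating by parts and letting $\varepsilon\to0$, we get
\begin{equation}\label{eq:blocki}
\int_M(-w)^s\ddb v\wedge\Omega\leq s\int_M(-w)^{s-1}\ddb w\wedge\Omega .
\end{equation}
Define $\|w\|^k=\sup_v\int_M(-w)^kH_k(v)$. Iterating~\eqref{eq:blocki} gives $\|w\|^k\leq k!\,E(w)$. Conversely, for $v=\max(w/\varepsilon,-1)$, Stokes' theorem gives
\[
\int_{\{w\leq-\varepsilon\}}H_k(w)=\varepsilon^k\int_{\{w\leq-\varepsilon\}}H_k(v)\leq\|w\|^k .
\]
Since $w<0$ in $M$ unless $w\equiv0$, it follows that $E(w)\leq\|w\|^k$. The quantity $\|w\|$ is subadditive, homogeneous and monotone in $|w|$, and $\|v_0\|<\infty$. This proves finiteness and~\eqref{eq:sum}.

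On $U_0$ we have $C\ddb v_0-\omega\in\Gamma_k$, so~\eqref{eq:garding} gives
\[
H_j(w)\leq C(\ddb w)^j\wedge(\ddb v_0)^{k-j}\wedge\omega^{n-k}\qquad\text{on }U_0.
\]
Hence $\int_{U_0}H_j(w)\leq CE(w+v_0)$. By~\eqref{eq:blocki} with $s=1$, the left side of~\eqref{eq:collar} is at most $CE(w+w'+v_0)$. This proves~\eqref{eq:collar}. For~\eqref{eq:poincare}, we may assume $E(w)=1$ by homogeneity. It remains to note that
\[
\int_M\eta H_j(w)=\int_Mw\,\ddb\eta\wedge(\ddb w)^{j-1}\wedge\omega^{n-j}
\leq C\int_{U_0}(-w)H_{j-1}(w)\leq C.\qedhere
\]
\end{proof}

\subsection{The approximating equations}

Let $T\geq1$, and let $b$ be continuous on $\Mb$ with $0<b\leq1$. Consider the problem
\begin{equation}\label{eq:W}
F(\ddb W)=b\,(1+W/T)\quad\text{in }M,\qquad W|_{\partial M}=0 .
\end{equation}
The function $0$ is a supersolution, while $-T$ and large multiples of $v_0$ are subsolutions. Hence there is a continuous solution $W_{b,T}\geq-T$, and it belongs to $\cE$. By Lemma~\ref{lem:measure},
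\begin{equation}\label{eq:energyW}
E(W_{b,T})\leq C\int_Mb\,H_{k-1}(W_{b,T}).
\end{equation}
Together with~\eqref{eq:poincare}, this bounds $E(W_{b,T})$ independently of $b$ and $T$. We write $W_T$ for the solution with $b\equiv1$. These functions have truncated logarithmic poles along the cycles.

\begin{lemma}\label{lem:poles}
Let $T>4\delta>0$, let $r_0$ be small, and put $\varepsilon=r_0e^{-T/2\delta}$. Let $G$ be the set of $x\in M_0$ with $\sup_{B(x,\varepsilon)}W_{b,T}>-T/4$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $b=1$ on the $2r_0$-neighborhood of a compact set $L$, then every $\Gamma_k$-cycle $(\mu,A)$ satisfies $\mu(G\cap L)\leq2C_0\delta\,\mu(M)$.
\item If $b\equiv1$ and $\delta=1/(4C_0)$, then $G\cap K=\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:reg}(b) to $W=W_{b,T}$ on $M_1$. On $G$ we have $\hat W>0$. Where $\hat W>0$, the maximizing point $y$ has $W(y)>-T/2$, and so
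\begin{equation}\label{eq:hatW}
F(\ddb\hat W)\geq\tfrac12b(y)-C_0\delta .
\end{equation}
Where $\hat W=0$, the function has a minimum, so $F(\ddb\hat W)\geq0$.

For a cycle we have $\langle\gamma,A\rangle\geq F(\gamma)$. By Lemma~\ref{lem:reg}(a), if $F(\ddb\hat W)\geq g$ with $g$ continuous, then $\int g\,d\mu\leq0$. By monotone convergence, the same holds for bounded lower semicontinuous $g$. For (a), take $g=\frac12\mathbf 1_O-C_0\delta$ with $O=\{\hat W>0,\ d(\cdot,L)<r_0\}$. For (b), take $g=\frac14\mathbf 1_{\{\hat W>0\}}$.
\end{proof}

For $0\leq j\leq k-1$, let $\cT_j$ be the set of weak limits on $M$ of currents $(\ddb w_i)^j$, where $w_i\in\cE$ has bounded energy. These are closed currents of order zero and finite mass. Their values lie in the closed convex cone generated by the forms $\gamma^j$ with $\gamma\in\Gamma_k$.

\begin{lemma}\label{lem:closed}
Let $\Theta\in\cT_j$, and let $h$ be a weak-$*$ limit point of $-W_T/T$ in $L^\infty(|\Theta|)$ as $T\to\infty$. Then $h\Theta$ is closed and has compact support, $h\Theta\wedge\omega^{n-j-1}$ is a $\Gamma_{j+1}$-cycle, and $h\geq1/4$ on $K$. If $j\leq k-2$, then $W_T/T\to0$ in $L^1(M\setminus N',|\Theta|)$.
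\end{lemma}

\begin{proof}
Let $\Theta=\lim(\ddb w_i)^j$, $W=W_T$ and $\Omega=(\ddb w_i)^j\wedge\omega^{n-j-1}$. For smooth functions,
\[
\int\eta\,\ii\,\partial W\wedge\bar\partial W\wedge\Omega
=\frac12\int W^2\,\ddb\eta\wedge\Omega+\int\eta(-W)\ddb W\wedge\Omega .
\]
The right side is continuous under uniform approximation. For our functions it is at most $CT$, by Lemma~\ref{lem:energy}. We apply Lemma~\ref{lem:algebra}(b) and the Cauchy--Schwarz inequality to smooth approximations and pass to the limit. It follows that $d(W_T\Theta)$ has mass at most $C\sqrt T$ on $M_1$. Hence $h\Theta$ is closed on $M_1$. By~\eqref{eq:collar}, $h=0$ on $U_0$.

The cycle property follows from~\eqref{eq:garding} with $j+1$ in place of $k$, and the bound on $K$ follows from Lemma~\ref{lem:poles}(b). If $j\leq k-2$, the cycle is a $\Gamma_{k-1}$-cycle, so $h=0$ outside $N'$. This holds for every limit point, and $W_T\leq0$, which proves the last assertion.
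\end{proof}

\subsection{Averaged monotonicity}

For $x\in M_0$, choose holomorphic normal coordinates $z_x$ centered at $x$, measurably in $x$ and with uniform bounds. Put $B_x(r)=\{|z_x|<r\}$ and $\beta_x=\ddb|z_x|^2$, so that $\omega=\beta_x+O(|z_x|^2)$. Fix a small $r_1$ with $B_x(2r_1)\subset M_1$. Let $\mu$ be a finite measure on $M_0$. For a measure $\sigma$ and a $(j,j)$-current $\Theta$ of order zero, set
\[
\langle\sigma\rangle_j(r)=r^{2j-2n}\int\sigma(B_x(r))\,d\mu(x),\qquad
\sn_\Theta(r)=r^{2j-2n}\int\!\!\int_{B_x(r)}\Theta\wedge\beta_x^{n-j}\,d\mu(x).
\]
For closed $\Theta$, the Lelong--Jensen formula \cite[Chapter III]{Dem} reads
\begin{equation}\label{eq:jensen}
\sn_\Theta(r')-\sn_\Theta(r)=\int\!\!\int_{r\leq|z_x|<r'}\Theta\wedge(\ddb\log|z_x|^2)^{n-j}\,d\mu(x).
\end{equation}
It is a consequence of Stokes' theorem and does not require positivity.

Let $\cG$ be the set of smooth closed forms $\gamma\in\Gamma_k$ on $M_1$ with $\int_{M_1}\sigma_j(\gamma)\omega^n\leq1$ for $1\leq j\leq k$. For $\gamma\in\cG$, put
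\[
\sm_j=\langle\sigma_j(\gamma)\omega^n\rangle_j,\qquad \se_j=\langle e_j(\gamma)\omega^n\rangle_j .
\]
By~\eqref{eq:jensen} and Lemma~\ref{lem:algebra}(a),
\begin{equation}\label{eq:mono}
\sm_j(r)\leq C+C\int_r^{r_1}\se_j(s)\frac{ds}{s},\qquad 1\leq j\leq k-1 .
\end{equation}

\begin{definition}
The measure $\mu$ is \emph{regular} if there are $0<a\leq1$ and $C$ such that $\se_j(r)\leq Cr^a$ for all $\gamma\in\cG$, $r\leq r_1$ and $1\leq j\leq k-2$.
\end{definition}

By~\eqref{eq:mono}, the corresponding $\sm_j$ are then bounded. A measure dominated by a regular measure is regular.

\begin{lemma}\label{lem:regular}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\mu(B(y,r))\leq Cr^{2p+1}$ for all $y$ and $r$, then $\mu$ is regular.
\item Let $R$ be a closed positive current of bidimension $(p,p)$ supported in $M_0$, whose value at almost every $x$ is a multiple of a single $p$-plane $L_x$. Then its trace measure is regular.
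\item If $(\mu,A)$ is a $\Gamma_k$-cycle with $\rank A=p$ almost everywhere, then $\sm_1$ is bounded uniformly in $\gamma\in\cG$ and $r\leq r_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fubini's theorem gives $\sm_{k-1}(r)\leq Cr$. By Lemma~\ref{lem:algebra}(a) and H\"older's inequality,
\[
\se_j\leq\sm_{j-1}^{1-1/(k-j)}\,\sm_{k-1}^{1/(k-j)} .
\]
Since $\sm_0$ is bounded,~\eqref{eq:mono} and induction on $j$ give $\se_j(r)\leq Cr^{1/k}$.

For (b) and (c), let $L_x$ be the given plane or the range of $A(x)$. Transport it to nearby points $y$ by the coordinates $z_x$, and put
\[
\sq_j(r)=r^{2j-2n}\int\!\!\int_{B_x(r)}Q_j(\gamma(y),L_x)\,\omega^n(y)\,d\mu(x),
\qquad \overline\sm_j(r)=1+\sup_{r\leq s\leq r_1}\sm_j(s).
\]
We claim that
\begin{equation}\label{eq:q}
\sq_j(r)\leq Cr\,\overline\sm_j(r)
\end{equation}
for $1\leq j\leq k-1$ in case (b), and for $j=1$ in case (c). Given this, Lemma~\ref{lem:algebra}(c) yields $\se_j(r)\leq Cr^{1/2}\overline\sm_j(r)$. Then~\eqref{eq:mono} and Gronwall's inequality bound $\overline\sm_j$, and both assertions follow.

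To prove~\eqref{eq:q}, let $\phi_r(x,y)$ be $\log(d(x,y)^2+r^2)$, multiplied by a fixed cutoff function of $d(x,y)$ which equals $1$ near $0$ and vanishes for $d\geq r_1/2$. It suffices to treat small $r$. Use $z_x$ as coordinates in both factors, and let $v$ be the difference of the two coordinates. The smooth function $d^2-|v|^2$ vanishes to fourth order at $(x,x)$. Hence, at the points $(x,y)$,
\begin{equation}\label{eq:phir}
\ddb\phi_r=\ddb\log(|v|^2+r^2)+O(1),
\end{equation}
uniformly in $r$.

\emph{Case \textup{(b)}.} Let $\alpha$ be a large multiple of the product metric, and put $\alpha_r=\alpha+\ddb\phi_r$. By~\eqref{eq:phir}, $\alpha_r\geq0$, and $\alpha_r\geq(4r^2)^{-1}\ddb|v|^2$ where $|v|<r$. The form $\gamma^j\wedge\omega^{p-1}$ is weakly positive by~\eqref{eq:garding}. Thus
\[
\Xi=R(x)\wedge(\gamma^j\wedge\omega^{p-1})(y)
\]
is a closed weakly positive current on $M\times M_1$, of bidimension $(m,m)$ with $m=n-j+1$. Stokes' theorem gives $\int\Xi\wedge\alpha_r^m=\int\Xi\wedge\alpha^m\leq C$.

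Up to a constant, $(\ddb|v|^2)^m$ is the average, over all $(j-1)$-planes $\Lambda\subset\mathbb C^n$, of the decomposable positive forms with kernel $\{v\in\Lambda\}$. The density of $\Xi\wedge(\ddb|v|^2)^m$ with respect to $\mu\otimes\omega^n$ is therefore comparable to the average of the value of $\gamma^j\wedge\omega^{p-1}$ on $L_x\wedge\Lambda$. As a function of $\Lambda$, this value is nonnegative and belongs to a fixed finite-dimensional space. So its average controls its maximum, which in turn controls $Q_j(\gamma,L_x)$. We conclude that $\sq_j(r)\leq Cr^{2j-2n+2m}=Cr^2$.

\emph{Case \textup{(c)}.} Let $S=(\mu,A)$. The integral over $y$ of $\gamma(y)\wedge(\ddb\phi_r)^n$ is $\partial\bar\partial$-exact in $x$. Hence
\[
\int S(x)\wedge\gamma(y)\wedge(\ddb\phi_r)^n=0 .
\]
By~\eqref{eq:phir},
\[
(\ddb\phi_r)^n=\frac{r^2\,(\ddb|v|^2)^n}{(|v|^2+r^2)^{n+1}}+O\big((|v|^2+r^2)^{1-n}\big).
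\]
The density of $S\wedge\gamma\wedge(\ddb|v|^2)^n$ with respect to $\mu\otimes\beta_x^n$ is
\[
\langle\gamma(y),A(x)\rangle=\tfrac1pQ_1(\gamma(y),L_x)+O(|v|^2)\,\sigma_1(\gamma(y)).
\]
Since $Q_1\geq0$, we obtain
\[
r^{-2}\sq_1(r)\leq C\int\!\!\int_{B_x(r_1)}\frac{\sigma_1(\gamma)\,\omega^n}{(|z_x|^2+r^2)^{n-1}}\,d\mu(x)\leq C|\log r|\,\overline\sm_1(r).
\]
This proves~\eqref{eq:q}.
\end{proof}

\subsection{The density estimate}

\begin{proposition}\label{prop:density}
There is a constant $C_*$, depending only on $(\Mb,\omega)$, such that every regular measure $\mu$ with compact support in $K\setminus N'$ satisfies
\[
\mu(M)\leq C_*\limsup_{r\to0}\ \sup_y\,r^{-2p}\mu(B(y,r)).
\]
\end{proposition}

\begin{proof}
We first define currents $\Theta_j\in\cT_j$ for $0\leq j\leq k-2$, independently of $\mu$. Let $\Theta_0=1$. Given $\Theta_j=\lim_i(\ddb w_i)^j$, put
\[
\sigma_T=\ddb W_T\wedge\Theta_j\wedge\omega^{n-j-1},
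\]
and let $\Theta^T$ be a weak limit point of $(\ddb(W_T+w_i))^{j+1}$ as $i\to\infty$. By~\eqref{eq:garding},
\begin{equation}\label{eq:sigmaT}
0\leq\sigma_T\leq\Theta^T\wedge\omega^{n-j-1}.
\end{equation}
By Lemma~\ref{lem:energy}, the energies and masses involved are bounded independently of $T$. Let $\Theta_{j+1}$ be a weak limit point of $\Theta^T$ as $T\to\infty$.

Let $\Theta\in\cT_j$ with $j\leq k-2$. By Lemma~\ref{lem:reg}(a), on $M_1$ it is a multiple of a limit of forms $\gamma^j$ with $\gamma\in\cG$. Since $\mu$ is regular, Lemma~\ref{lem:algebra}(a) gives $\Theta=\Theta'+\Theta''$, where $\Theta'$ is positive and
\begin{equation}\label{eq:almostpositive}
\langle|\Theta|\rangle_j(r)\leq C_\mu,\qquad \langle|\Theta''|\rangle_j(r)\leq C_\mu r^a .
\end{equation}
Here $C_\mu$ depends only on $\mu$ and the energy bound. By~\eqref{eq:jensen},
\begin{equation}\label{eq:almostmono}
\sn_\Theta(r)\leq\sn_\Theta(r')+C_\mu(r')^a\qquad\text{for }r\leq r' .
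\end{equation}
In particular, $\nu_j:=\lim_{r\to0}\sn_{\Theta_j}(r)$ exists, and $\nu_0=(2\pi)^n\mu(M)$.

Write $t_x=\log|z_x|^2$. By Lemma~\ref{lem:poles}(b), there is a constant $C_1$, independent of $\mu$, such that for large $T$,
\begin{equation}\label{eq:depth}
h_T:=-W_T/T\geq\tfrac14\quad\text{on }\{t_x\leq-C_1T\},\qquad x\in K .
\end{equation}
We claim that for $0\leq j\leq k-2$ and every sufficiently negative $t_0$,
\begin{equation}\label{eq:step}
\liminf_{T\to\infty}\frac1T\int_{-C_1T-1}^{t_0}\langle\sigma_T\rangle_{j+1}(e^{t/2})\,dt\geq\frac{\nu_j}{4}.
\end{equation}
Let $m=n-j$. Choose a smooth nondecreasing $\zeta$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put
\[
\phi(t)=\zeta(t+C_1T)-\zeta(t-t_0),\qquad
G_x=\int_{|z_x|^2}^\infty\phi(\log s)\,s^{-m}\,ds .
\]
The function $G_x$ is smooth and compactly supported. By Fubini's theorem, the integral in~\eqref{eq:step} is at least $\int\!\!\int G_x\,d\sigma_T\,d\mu(x)$. A direct computation gives
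\[
\ddb G_x\wedge\beta_x^{m-1}=-\phi(t_x)\,\kappa_1-\phi'(t_x)\,\kappa_2,
\]
where
\[
\kappa_1=(\ddb t_x)^m,\qquad \kappa_2=\ii\,\partial t_x\wedge\bar\partial t_x\wedge(\ddb t_x)^{m-1}.
\]
The forms $\kappa_1,\kappa_2$ are strongly positive. They and $\ddb G_x$ are $O(|z_x|^{-2m})$, uniformly in $T$. We integrate by parts, and replace $\omega$ by $\beta_x$ using the first bound in~\eqref{eq:almostpositive}. This gives
\begin{multline*}
\frac1T\int\!\!\int G_x\,d\sigma_T\,d\mu\geq-C_\mu e^{t_0}\\
+\int\!\!\int h_T\Big(\phi(t_x)\kappa_1+\zeta'(t_x+C_1T)\kappa_2-\zeta'(t_x-t_0)\kappa_2\Big)\wedge\Theta_j\,d\mu .
\end{multline*}
Consider the three terms in the last integral. Since $0\leq h_T\leq1$, the first is at least $-C_\mu e^{at_0/2}$ by~\eqref{eq:almostpositive}. For the second, Stokes' theorem gives
\[
\int\!\!\int\zeta'(t_x+C_1T)\,\kappa_2\wedge\Theta_j\,d\mu=\int\zeta'(t+C_1T)\,\sn_{\Theta_j}(e^{t/2})\,dt\longrightarrow\nu_j .
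\]
By~\eqref{eq:depth} and~\eqref{eq:almostpositive}, the second term is thus at least $\nu_j/4-o(1)$. The third tends to $0$ by Lemma~\ref{lem:closed}, provided that the balls $\{t_x\leq t_0\}$, $x\in\supp\mu$, avoid $N'$. This proves~\eqref{eq:step} up to an error $C_\mu e^{at_0/2}$. The left side of~\eqref{eq:step} does not depend on $t_0$, so the claim follows by letting $t_0\to-\infty$.

Suppose $j<k-2$. By~\eqref{eq:sigmaT}--\eqref{eq:almostmono},
\[
\langle\sigma_T\rangle_{j+1}(r)\leq\sn_{\Theta^T}(r')+C_\mu(r')^a\qquad\text{for }r\leq r'=e^{t_0/2}.
\]
For almost every $r'$, we have $\sn_{\Theta^T}(r')\to\sn_{\Theta_{j+1}}(r')$ along the sequence defining $\Theta_{j+1}$. Inserting this into~\eqref{eq:step} and letting $r'\to0$, we obtain $\nu_j\leq4C_1\nu_{j+1}$. Hence $\mu(M)\leq C\nu_{k-2}$.

For $j=k-2$, Fubini's theorem gives
\[
\langle\sigma_T\rangle_{k-1}(r)\leq\sigma_T(M)\,\sup_y\,r^{-2p}\mu(B(y,2r)).
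\]
The mass $\sigma_T(M)$ is bounded independently of $T$ and $\mu$, so~\eqref{eq:step} proves the proposition.
\end{proof}

\subsection{Analyticity of the obstruction}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
\emph{Step 1. Every $\Gamma_k$-cycle has rank $p$ almost everywhere outside $N'$.} Otherwise Lemma~\ref{lem:cycles}(a) gives a nonzero measure with compact support in $K\setminus N'$ and $\mu(B(y,r))\leq Cr^{2p+1}$. It is regular by Lemma~\ref{lem:regular}(a), which contradicts Proposition~\ref{prop:density}.

\smallskip
\emph{Step 2. The set $N_k$ is analytic.} Let $R$ be as in Lemma~\ref{lem:regular}(b) and supported in $K$. Let $\mu$ be its trace measure, and let $\nu(x)=\lim_{r\to0}r^{-2p}\mu(B(x,r))$, a fixed multiple of the Lelong number. We apply Proposition~\ref{prop:density} to the restrictions of $\mu$ to compact subsets of $\{\nu\leq s\}\setminus N'$ on which this limit is uniform. By Egorov's theorem,
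\begin{equation}\label{eq:lelong}
\mu(\{\nu\leq s\}\setminus N')\leq4^pC_*s\qquad\text{for all }s\geq0 .
\end{equation}
Take $R=\sum[V_i]$, where the $V_i\not\subset N'$ are finitely many distinct compact irreducible subvarieties of dimension $p$. Its Lelong number is $1$ almost everywhere, so~\eqref{eq:lelong} bounds the total volume of the $V_i$ uniformly. Each $V_i$ lies in $M_0$, so its volume has a uniform positive lower bound by Lelong's inequality. Hence there are only finitely many such subvarieties, and $N_k$ is their union with $N'$.

\smallskip
\emph{Step 3. No $\Theta\in\cT_{k-1}$ has mass on $K\setminus N_k$.} Let $h$ be given by Lemma~\ref{lem:closed}, and put $R=\mathbf 1_{M\setminus N'}h\Theta$. By Step 1, $R\wedge\omega^{p-1}$ has rank $p$ at almost every $x$. Let $L_x$ be its range. By the Cauchy--Schwarz inequality, Lemma~\ref{lem:algebra}(b) extends to the closed convex cone generated by the forms $\gamma^{k-1}$. Hence $\xi\wedge R(x)=0=\bar\xi\wedge R(x)$ for all $\xi$ vanishing on $L_x$. These $\xi$ form a space of dimension $k-1$, so $R(x)$ is a multiple of the plane $L_x$. The multiple is positive because the trace is.

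Thus $R$ is positive, of finite mass, and closed outside $N'$. By the Skoda--El Mir theorem \cite[Chapter III]{Dem}, it is closed on $M$. It is supported in $K$. By~\eqref{eq:lelong} with $s=0$, it is carried by the union of the sets $\{\nu\geq1/i\}$. By Siu's theorem~\cite{Siu}, these are compact analytic sets of dimension at most $p$. Components of smaller dimension carry no mass, so $R$ is carried by $N_k$. Since $h\geq1/4$ on $K$, the assertion follows.

\smallskip
\emph{Step 4. Every $\Gamma_k$-cycle is supported in $N_k$.} Suppose not. By Lemma~\ref{lem:cycles}(b), there is a cycle $(\mu,A)$ with $\mu(M)=1$ and $\mu(N_k)=0$. Choose a compact set $L\subset K\setminus N_k$ with $\mu(L)\geq1/2$. Let $0<b_i\leq1$ be continuous, equal to $1$ on the $1/i$-neighborhood of $L$ and to $1/i$ outside the $2/i$-neighborhood. Then
\[
\tau_i:=\sup\Big\{\int_Mb_iH_{k-1}(w)\ \Big|\ w\in\cE,\ E(w)\leq1\Big\}\longrightarrow0 ,
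\]
since otherwise some element of $\cT_{k-1}$ would have mass on $L$. By~\eqref{eq:energyW} and homogeneity, $w=W_{b_i,T}$ satisfies $E(w)^{1/k}\leq C\tau_i$. By Step 1 and Lemma~\ref{lem:regular}(c), it follows that
\[
\langle H_1(w)\rangle_1(r)\leq C\tau_i\qquad\text{for all }r\leq r_1,
\]
with $C$ independent of $i$ and $T$.

Let $\bar w_\varepsilon(x)$ be the mean of $w$ over $B(x,\varepsilon)$. The Dirichlet Green function of $M$ is $O(d^{2-2n})$. Hence, for small $\varepsilon$,
\[
-\int\bar w_\varepsilon\,d\mu\leq C\int\!\!\int\frac{H_1(w)(y)}{(d(x,y)+\varepsilon)^{2n-2}}\,d\mu(x)\leq C\tau_i|\log\varepsilon| .
\]
Now apply Lemma~\ref{lem:poles}(a) with $\delta=1/(8C_0)$ and $r_0=1/(2i)$. For $\varepsilon=r_0e^{-4C_0T}$, it shows that $\bar w_\varepsilon\leq-T/4$ on a set of measure at least $1/4$. Therefore
\[
T/16\leq C\tau_i\,(4C_0T+\log2i).
\]
Letting first $T\to\infty$ and then $i\to\infty$ gives a contradiction. This completes the induction.
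\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levi}]
The set $N_k$ is analytic by Proposition~\ref{prop:key}. For $U$ open, Lemma~\ref{lem:duality} with $\chi=0$, $\cC=\Gamma_k$, $L=\Mb\setminus U$ and $Z=\varnothing$ gives a function $u$ which is strictly $k$-subharmonic outside $U$. If $N_k=\varnothing$, take $U=\varnothing$. Then $\eta u+sv_0$ is a strictly $k$-subharmonic defining function for large $s$. Conversely, such a function excludes nonzero cycles, and so $N_k=\varnothing$.
\end{proof}

\begin{remark}\label{rem:hermitian}
Theorem~\ref{thm:levi} fails for Hermitian metrics. Let $M$ be the complement of thin tubes around two disjoint lines in $\mathbb P^3$. The Levi form has a positive eigenvalue, so it has positive trace for a suitable Hermitian metric. Every surface in $\mathbb P^3$ meets the lines, so $N_2=\varnothing$. A strictly $2$-subharmonic defining function could be taken to be Morse, with all indices at most $4$. This is impossible, because $\partial M$ is disconnected and hence $H_5(M)\neq0$.
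\end{remark}

\section{Solvability of the Dirichlet problem}

\subsection{Reduction to the compact subvarieties}

Assume the hypotheses of Theorem~\ref{thm:cones}(1). By~\eqref{eq:restriction}, we may choose $v_0$ so that, in addition, $\ddb v_0\in\Gamma$ on $\{v_0>-1\}$. Then every $\Gamma$-cycle is supported in $M_0$.

\begin{lemma}\label{lem:othercones}
Every $\Gamma$-cycle $S=(\mu,A)$ is a $\Gamma_k$-cycle.
\end{lemma}

\begin{proof}
Let $\Sigma=\supp S$. If $\ddb\phi\in\Gamma$ near $x_0\in\Sigma$, then $\phi|_\Sigma$ has no local maximum at $x_0$. Otherwise we make the maximum strict by subtracting $\varepsilon|z|^2$. We then test $S$ near $x_0$ with $\kappa(\phi)$, where $\kappa$ is convex, nondecreasing, and vanishes exactly up to a level slightly below $\phi(x_0)$. The result is positive, a contradiction.

The same holds if $\ddb\phi\in\Gamma_k$. Indeed, we may assume that the maximum is strict and that the real Hessian of $\phi$ at $x_0$ is nondegenerate. For each small linear function $\ell$, the restriction of $\phi+\ell$ to $\Sigma$ has a local maximum at some $x_\ell$, and $x_\ell\to x_0$ as $\ell\to0$. If $d(\phi+\ell)(x_\ell)\neq0$, then~\eqref{eq:restriction} and $\Gamma_{k-1}\subset\Gamma_\infty$ give $\ddb e^{s(\phi+\ell)}\in\Gamma$ at $x_\ell$ for large $s$. This was excluded above. So $d\phi(x_\ell)=-d\ell$, and by the inverse function theorem the points $x_\ell\in\Sigma$ fill a neighborhood of $x_0$. Then $\phi$ itself has a local maximum, although $\Delta\phi>0$.

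If $k=1$, a solution of $\Delta v=1$ now shows that $S=0$. Let $k\geq2$, and let $\hat W$ be the function in the proof of Lemma~\ref{lem:poles}(b). By~\eqref{eq:hatW}, Lemma~\ref{lem:reg}(a) and the preceding paragraph, $\hat W|_\Sigma$ cannot have a positive maximum. Hence $W_T\leq-T/4$ on $\Sigma$ for large $T$. The functions $W_T$ are bounded in $L^1$, by~\eqref{eq:poincare} and Green's formula. Thus $\sum_i2^{-i}W_{4^i}$ is an integrable subharmonic function equal to $-\infty$ on $\Sigma$. It follows that $\Sigma$ has Hausdorff dimension at most $2n-2$.

By Lemma~\ref{lem:cycles}(a), the range of $A$ lies in a hyperplane almost everywhere. On a hyperplane, every $\gamma\in\Gamma_k$ agrees with an element of $\Gamma$, by~\eqref{eq:restriction}. Hence $\langle\gamma,A\rangle\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}(1)]
Let $\cC=\{\gamma\in\Gamma\mid f(\gamma)>\psi\}$. Its fibers are convex and contain all large multiples of any element of $\Gamma$. Hence $\cC+\overline\Gamma\subset\cC$. Suppose that there is a strict subsolution near $N_k$. By Lemma~\ref{lem:othercones}, Proposition~\ref{prop:key} and Lemma~\ref{lem:duality}, there is a strict subsolution $u$ on $\Mb$. Extend $\varphi$ smoothly. For large $s$, the function
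\[
\underline u=u+(1-\eta)(\varphi-u)+sv_0
\]
is a subsolution with boundary values $\varphi$, and Theorem~\ref{thm:known} applies.

Conversely, let $u$ be a solution, with linearized operator $\mathcal L$. Solve $\mathcal Lv=1$ with zero boundary values. Then $u+\varepsilon v$ is a strict subsolution for small $\varepsilon>0$.
\end{proof}

\subsection{Subsolutions near a compact analytic set}

We say that a closed form $\theta$ is \emph{positive near} a compact set $Z$ if $\theta_u\in\cC_{k,l}$ near $Z$ for some smooth $u$. The next proposition is a version of the criterion in~\cite{FLZZ1} for neighborhoods of singular sets. The induction and gluing follow~\cite{DP,Chen,Song}, and the idea of passing to quasi-plurisubharmonic potentials comes from~\cite{FLZZ1,FLZZ2}. We give a proof because our ambient manifold is not closed.

\begin{proposition}\label{prop:near}
Let $Z\subset M$ be a compact analytic set. Suppose that $\theta+t\omega$ is positive near $Z$ for all $t>0$, and that $I_V(\theta)>0$ for all irreducible $V\subset Z$ with $\dim V\geq p$. Then $\theta$ is positive near $Z$.
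\end{proposition}

\begin{proof}
We use induction on $m=\dim Z$, starting from the empty set. Let $q=n-m$, and let $V$ be an $m$-dimensional component of $Z$. We claim that there is a proper analytic subset $V'\subset V$, containing $V\cap Z_{\rm sing}$, with the following property.

\smallskip
\noindent$(*)$ \emph{For every compact $L\subset V\setminus V'$ and every $\Lambda>0$, there is a continuous $w:V\to[-\infty,\infty)$ such that $w>\Lambda$ on $L$ and $\{w\geq0\}\subset Z_{\rm reg}$. Near $\{w\geq0\}$, the function $w$ is smooth and $\theta|_V+\ddb w\in\cC_{k-q,l-q}$.}
\smallskip

If $m<p$, the last condition is empty and the claim is clear. Let $m\geq p$.

\smallskip
\emph{Step 1. A strict subsolution on a resolution.} Take an embedded resolution $\pi:Y\to V$, and omit $\pi^*$ from the notation. There are a proper analytic subset $D\subset V$ containing $V\cap Z_{\rm sing}$, a K\"ahler form $\tilde\omega$ on $Y$, and a function $\rho\leq0$ tending to $-\infty$ along $\pi^{-1}(D)$, with the following properties. Outside $\pi^{-1}(D)$, the map $\pi$ is an isomorphism, $\rho$ is smooth, and
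\begin{equation}\label{eq:rho}
\omega+\ddb\rho\geq\tilde\omega .
\end{equation}
For $t>0$, choose $\theta_t=\theta+t\omega+\ddb u_t\in\cC_{k,l}$ near $Z$. Let $(\mathbb T,\omega_{\mathbb T})$ be a flat torus of dimension $n-k$. For $R,\tau>0$, define
\[
\omega'=\omega+\tau\tilde\omega,\quad\theta'=\theta_t+R\tau\tilde\omega\quad\text{on }Y,
\qquad
\omega''=\omega'+\omega_{\mathbb T},\quad\theta''=\theta'+R\omega_{\mathbb T}\quad\text{on }Y\times\mathbb T .
\]
The same formulas define $\omega''$ and $\theta''$ on a neighborhood of $Z\times Y\times\mathbb T$ in $M\times Y\times\mathbb T$. There the eigenvalues of $\theta''$ are those of $\theta_t$ together with $m+n-k$ copies of $R$. For large $R$, depending on $t$ but not on $\tau$, they lie in $\cC_{m+n,\,l+m+n-k}$. We restrict to the graph of $\pi$, which has codimension $n$. This shows that $\theta''\in\cC:=\cC_{m,\,l+m-k}$ on $Y\times\mathbb T$.

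Let $P=P_{m,\,l+m-k}$ and
\[
a=\int_{Y\times\mathbb T}P(\theta'')\,dV_{\omega''}\Big/\int_{Y\times\mathbb T}P'(\theta'')\,dV_{\omega''}.
\]
As $R\to\infty$, the polynomials $R^{k-n}P(\lambda,R,\dots,R)$ and $R^{k-n}P'(\lambda,R,\dots,R)$ tend to $P_{k-q,l-q}(\lambda)$ and $P'_{k-q,l-q}(\lambda)$. Also
\[
I_V(\theta)=\int_VP_{k-q,l-q}(\theta|_V)\,\omega^m>0 ,
\]
and all these integrals are cohomological. Hence there is $a_0>0$ such that $a\geq a_0$ if we choose first $t$ small, then $R$ large, and then $\tau$ small. We fix them so that also $t+(n+1)R\tau<a/2$.

For $s>0$, let $U_s$ be the continuous solution of $F_{\cC}(\theta''+\ddb U_s)=sU_s$ on $Y\times\mathbb T$. By comparison, $U_s\geq0$ and $U_s$ is invariant under $\mathbb T$. Lemma~\ref{lem:measure} and Stokes' theorem give $s\max U_s\geq a$. Thus $\tilde U_s=U_s-\max U_s$ satisfies $F_{\cC}(\theta''+\ddb\tilde U_s)\geq a+s\tilde U_s$. Let $u$ be the upper half-relaxed limit~\cite{CIL} of $\tilde U_s$ as $s\to0$. It is an upper semicontinuous function on $Y$ with $\max u=0$ and
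\[
F_{\cC^R}(\theta'_u)\geq a,\qquad\text{where }\ \cC^R=\{\lambda\in\R^m\mid(\lambda,R,\dots,R)\in\cC\}
\]
and eigenvalues are taken with respect to $\omega'$. By~\eqref{eq:restriction},
\[
\cC^R\subset\cC_{k-q,l-q}\cap\{\min_i\lambda_i>-nR\}.
\]
In particular, $u$ is quasi-plurisubharmonic.

\smallskip
\emph{Step 2. Proof of $(*)$.} Apply Lemma~\ref{lem:reg}(b), with $\delta$ and $r_0$ so small that $F_{\cC^R}(\theta'_{\hat u})\geq3a/4$ on $\{\hat u>0\}$. By Siu's theorem, the set $Y_\delta$ of points $x$ where $u\leq\delta\log d(x,\cdot)+O(1)$ is a proper analytic subset of $Y$. Put $V'=D\cup\pi(Y_\delta)$. As $\varepsilon\downarrow0$, the function $\hat u$ increases to $+\infty$ outside $Y_\delta$, uniformly on compact sets by Dini's theorem.

By Lemma~\ref{lem:reg}(a), there is a continuous $\tilde u$ with $|\tilde u-\hat u|<1$ which is smooth on $\{\hat u>1\}$ and satisfies $F_{\cC^R}(\theta'_{\tilde u})>a/2$ there. On this set, $\theta'_{\tilde u}+nR\omega'\geq0$. Since $\omega\leq\omega'$, outside $\pi^{-1}(D)$ the eigenvalues of
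\[
(\theta'_{\tilde u}+nR\omega')-nR\omega=\theta_t+\ddb\tilde u+(n+1)R\tau\tilde\omega
\]
with respect to $\omega$ are at least those of $\theta'_{\tilde u}$ with respect to $\omega'$. By~\eqref{eq:rho} and the choice of $t$ and $\tau$, the function
\[
w=\tilde u+u_t-\max_Vu_t+(n+1)R\tau\rho-2
\]
satisfies $(*)$ when $\varepsilon$ is small.

\smallskip
\emph{Step 3. Gluing.} Let $Z'$ be the union of the sets $V'$ and of the components of $Z$ of dimension less than $m$. By induction, $\theta_{u'}\in\cC_{k,l}$ on a neighborhood $U'$ of $Z'$. We may assume $2\leq u'\leq\Lambda-2$ for some $\Lambda$. Choose an open set $U''$ with $Z'\subset U''\Subset U'$, and apply $(*)$ to each $V$ with $L=V\setminus U''$.

Near the compact set $\{w\geq0\}$, extend $w$ smoothly to $M$ and add a large multiple of $d(\cdot,Z)^2$. By~\eqref{eq:restriction}, the extension satisfies $\theta_w\in\cC_{k,l}$ near this set. On $Z\cap U'$, we have $w<u'-1$ where $w<1$, and $w>u'+1$ outside $U''$. The regularized maximum of $w$ and $u'$ is therefore well defined and smooth near $Z$. It shows that $\theta$ is positive near $Z$.
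\end{proof}

\subsection{The numerical criterion}

\begin{proof}[Proof of Theorem~\ref{thm:numerical}]
Clearly (i) implies (ii). Suppose that $u$ solves~\eqref{eq:quotient}. By ellipticity and~\eqref{eq:restriction}, the restriction of $\chi_u+t\omega$ to $V_{\rm reg}$ lies in $\cC_{k-q,l-q}$ for $t\geq0$. Integration over $V$ gives (iii).

Assume (iii). The set of $t\geq0$ for which $\chi+t\omega$ is positive near $N_k$ is open and contains all large $t$. By Proposition~\ref{prop:near}, it is also closed. Hence $\chi$ is positive near $N_k$, and Theorem~\ref{thm:cones}(1) gives (i).

If $\chi\in\Gamma_k$, both integrals in $I_V(\chi)$ are positive. So $I_V(\chi)>0$ implies $I_V(s\chi)>0$ for $s\geq1$, and the same argument applies to the path $s\chi$. If $l=0$, then $I_V$ does not involve $c$, since $q\geq1$. For a function $c$, we therefore construct the subsolution near $N_k$ with the constant $\max c$.
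\end{proof}

\section{Counterexamples for the remaining cones}

We prove Theorem~\ref{thm:cones}(2). Put $m=n-1$ and $\Gamma'=\Gamma_\infty\subset\R^m$, and assume that $\Gamma'$ is none of $\Gamma_0,\dots,\Gamma_m$. Then $m\geq2$. Also $\Gamma'\subset\Gamma_1$, as for every proper convex symmetric cone containing $\Gamma_m$. For $x=(x_2,\dots,x_m)\in\Gamma'_\infty$ and $s\geq0$, let
\[
J(a,s,x)=\begin{pmatrix}a&\sqrt s\\ \sqrt s&x_2\end{pmatrix}\oplus\operatorname{diag}(x_3,\dots,x_m),
\qquad
\Phi_x(s)=\inf\{a\mid J(a,s,x)\in\Gamma'\}.
\]
The function $\Phi_x$ is finite by~\eqref{eq:restriction}, and continuous by convexity. The matrix lies in $\Gamma'$ for $a>\Phi_x(s)$, and outside $\overline{\Gamma'}$ for $a<\Phi_x(s)$.

\begin{lemma}\label{lem:nonaffine}
For some $x$, the function $\Phi_x$ is not affine.
\end{lemma}

\begin{proof}
Suppose that every $\Phi_x$ is affine. Fix $\lambda''=(\lambda_3,\dots,\lambda_m)$ such that the slice $D=\{(\lambda_1,\lambda_2)\mid\lambda\in\Gamma'\}$ is nonempty. Let $(a_0,\infty)$ be its projection, where $a_0\geq-\infty$, and let $(\delta,\delta)\in\partial D$. If $\delta=a_0$, then $D=(\delta,\infty)^2$. Otherwise take $x=(\delta,\lambda'')$, so that $\Phi_x(s)=\delta+\kappa s$ with $\kappa\geq0$. Computing the eigenvalues of $J(\Phi_x(s),s,x)$, we see that $\partial D$ is the branch through $(\delta,\delta)$ of
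\[
(\lambda_1-\delta)+(\lambda_2-\delta)+\kappa(\lambda_1-\delta)(\lambda_2-\delta)=0 .
\]
Denote this region by $D(\delta,\kappa)$, and the quadrant by $D(\delta,\infty)$. If $\kappa=0$, then $a_0=-\infty$ and $\lambda_1+\lambda_2$ is constant on $\partial D$. If $\kappa>0$, then $a_0=\delta-1/\kappa$ and $(\lambda_1-a_0)(\lambda_2-a_0)$ is constant on $\partial D$.

We show by induction on $m$ that a cone $\Gamma'$ of our kind, all of whose slices are $\varnothing$, $\R^2$ or some $D(\delta,\kappa)$, is one of $\Gamma_0,\dots,\Gamma_m$. This is clear if $m=1$ or $\Gamma'=\R^m$. Since $\kappa$ ranges over the compact interval $[0,\infty]$, this family of slices is closed under increasing unions. So the induction hypothesis applies to $\Gamma'_\infty$, and $\Gamma'_\infty=\Gamma_{j-1}$ for some $1\leq j\leq m$.

For a nonempty slice we then have $a_0=-\infty$ if $j=1$, and $a_0=-\sigma_{j-1}(\lambda'')/\sigma_{j-2}(\lambda'')$ if $j\geq2$. In both cases $\sigma_j$ is constant on $\partial D$. By symmetry, the function $x\mapsto\sigma_j(\Phi_x(0),x)$ is constant along all coordinate lines in $\Gamma_{j-1}$. Hence it is constant, and by homogeneity it vanishes. Thus $\Gamma'=\Gamma_j$, contrary to our assumption.
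\end{proof}

\begin{lemma}\label{lem:torus}
On $B=(\mathbb C/(\mathbb Z+\ii\,\mathbb Z))^m$ there are cohomologous K\"ahler forms $\omega_\pm$ and cohomologous closed forms $\gamma_\pm$, with $[\gamma_\pm]\in2\pi H^2(B,\mathbb Z)$, such that at every point
\[
\gamma_+\in\Gamma'\ \text{ with respect to }\omega_+,\qquad
\gamma_-\notin\overline{\Gamma'}\ \text{ with respect to }\omega_- .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nonaffine}, there are $x$ and $s_1,s_2>0$, with mean $s$, such that $2\Phi_x(s)\neq\Phi_x(s_1)+\Phi_x(s_2)$. Consider the function on $\R/\mathbb Z$ equal to $s/s_i$ on an interval of length $s_i/(2s)$, for $i=1,2$. Smoothing it, we obtain $g>0$ with mean $1$ and
\[
a_1:=\int_0^1g\,\Phi_x(s/g)\ \neq\ \Phi_x(s)=:a_0 .
\]
Regard $g$ as a function of $\operatorname{Re}z_1$. The flat metric $\omega_0$ and $\omega_1=\operatorname{diag}(g,1,\dots,1)$ are cohomologous K\"ahler forms. For $a$ strictly between $a_0$ and $a_1$, the forms
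\[
\gamma_0=J(a,s,x),\qquad \gamma_1=J\big(g\,\Phi_x(s/g)+a-a_1,\,s,\,x\big)
\]
are closed and cohomologous. The eigenvalues of $J(a',s,x)$ with respect to $\omega_1$ are those of $J(a'/g,s/g,x)$. Hence, with respect to $\omega_i$, the form $\gamma_i$ lies in $\Gamma'$ everywhere if $a>a_i$, and outside $\overline{\Gamma'}$ everywhere if $a<a_i$. These conditions are open. After adding a small constant form and rescaling, the class lies in $2\pi H^2(B,\mathbb Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}(2)]
Choose a holomorphic line bundle on $B$ with Hermitian norms $|\cdot|_\pm$ such that $t_\pm=\log|\cdot|_\pm^2$ satisfies $\ddb t_\pm=\gamma_\pm$ outside the zero section. We identify $B$ with the zero section and omit pullbacks. Let $\Mb=\{t_+\leq0\}$ be the disc bundle. Write $\omega_-=\omega_++\ddb\phi$. Choose $\zeta\in C_c^\infty((-4,-1))$ with $0\leq\zeta\leq1$ and $\zeta=1$ near $-2$, and put
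\[
\omega=\omega_++\ddb\big(\zeta(t_+/T)\,\phi+\Psi(t_+)\big),\qquad
\Psi(t)=\Lambda\,(e^t+e^{-10T})^{1/T}.
\]
This form is smooth on $\Mb$. We have $0<\Psi'\leq2\Lambda/T$ and $\Psi''>0$, and $\Psi''$ is comparable to $\Lambda/T^2$ on $[-4T,0]$. The horizontal part of $\omega$ is $(1-\zeta)\omega_++\zeta\omega_-+O(\Lambda/T)$. The cutoff contributes mixed terms of size $O(1/T)$, and a term $O(1/T^2)\,\ii\,\partial t_+\wedge\bar\partial t_+$. Hence $\omega$ is K\"ahler if we take first $\Lambda$ and then $T$ large.

The complex tangent spaces of $\partial M$ and of $\Sigma=\{t_-=-2T\}$ project isomorphically onto $TB$. On them, $\omega$ equals $\omega_++O(1/T)$ and $\omega_-+O(1/T)$, respectively. So, for large $T$, the Levi form $\gamma_+$ of $\partial M$ lies in $\Gamma'$, and the Levi form $\gamma_-$ of $\Sigma$ lies outside $\overline{\Gamma'}$.

Let $\chi=s\gamma_+$. Since $\omega|_B=\omega_+$, it follows from~\eqref{eq:restriction} that $\gamma_++C\ddb e^{t_+}\in\Gamma$ along $B$ for large $C$. For large $s$ there is thus a strict subsolution near $B$.

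Let $Z\subset M$ be any compact analytic set. Let $p'$ be the least rank of a nonzero $(1,1)$-vector which is nonnegative on $\Gamma$. By unitary invariance, each element of $\Gamma$ has at least $n-p'+1$ positive eigenvalues. By~\eqref{eq:restriction}, so does $\ddb e^{t_+}$ outside $B$. Through any point outside $B$ there is therefore a local submanifold of dimension $n-p'+1$ on which $e^{t_+}$ is strictly plurisubharmonic. By the maximum principle, all components of $Z$ of dimension at least $p'$ lie in $B$. By Lemma~\ref{lem:cycles}(a), $\Gamma$-cycles supported in $Z$ have no mass on the other components. Lemma~\ref{lem:duality} then gives a strict subsolution near $Z$.

Finally, suppose that $\chi_u\in\Gamma$ on $\Mb$. The function $U=u+st_+$ satisfies $\ddb U\in\Gamma$ outside $B$ and tends to $-\infty$ along $B$. Its maximum over $\{t_-\leq-2T\}$ is therefore attained at a point of $\Sigma$. On the complex tangent space there, $\ddb U\leq\kappa\gamma_-$ for some $\kappa\geq0$. By~\eqref{eq:restriction}, this forces $\kappa\gamma_-\in\Gamma'$, a contradiction.
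\end{proof}

\end{document}
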